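\documentclass[a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}

\title{Counting the visits of a weakly reinforced random walk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the scaling limit of the vertex-reinforced random walk on $\Z$ with weights $w(k)\sim k^\alpha$, for every $0<\alpha<1/2$. Its range grows almost surely like a constant times $n^{(1-2\alpha)/(2-2\alpha)}$, and its occupation profile has a deterministic shape. Inside this range, the walk converges to a stationary diffusion of Bessel type. The proof also covers sublinear edge reinforcement, where it gives at deterministic times the limit law that T\'oth obtained at independent geometric times.
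\end{abstract}

\section{Introduction}

The vertex-reinforced random walk, which goes back to Pemantle \cite{Pem}, is attracted by the sites that it has often visited. On $\Z$, it is a nearest neighbor process $(X_n)_{n\ge0}$ started from $0$, which jumps from $x$ to $x\pm1$ with probability proportional to $w(Z_n(x\pm1))$. Here $w$ is a non-decreasing weight function and
$$Z_n(x)=\mathrm{Card}\{0\le k\le n: X_k=x\}.$$
Suppose that $w(k)$ is of order $k^\alpha$. For linear weights, the walk ends up on five sites \cite{PV,Tar}. Volkov \cite{Vol} showed that it ends up on two sites when $\alpha>1$, and has an infinite range when $\alpha<1$. For $\alpha<1/2$, recurrence was established by Chen and Kozma \cite{CK} and by Singh \cite{Singh}, after a zero-one law of Schapira \cite{Sch}. These results leave open how far the recurrent walk goes in $n$ steps, how often it returns to the origin, and where it stands at time $n$. To the best of my knowledge, even the exponents were unknown.

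More is understood when edges are reinforced, because the numbers of crossings, taken at suitable stopping times, then form a Markov chain in the space variable. T\'oth \cite{Toth} used this Ray--Knight property for sublinear power weights. He proved that the rescaled local times converge in probability to a deterministic profile, and found the limit law of the position at an independent geometric time. The passage to deterministic times has since been made for other classes of walks interacting through their edges: repulsion on directed edges \cite{MPV,MM}, asymptotically free walks \cite{KMP}, the true self-avoiding walk \cite{KP}, and polynomial repulsion \cite{KMMP} (see also \cite{Yu}). I know of no such result for the reinforced class of \cite{Toth}. For vertex reinforcement, the spatial Markov property is not available at all.

We treat both models. Fix $0<\alpha<1/2$ and set
$$\beta=\frac1{1-2\alpha},\qquad \kappa=\beta-1=2\alpha\beta .$$
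We first show that there are a constant $a>0$ and a deterministic sequence $R_n$, proportional to $n^{(1-2\alpha)/(2-2\alpha)}$, such that almost surely
\begin{equation}\label{E:intro1}
\max_{k\le n}X_k\sim R_n\quad\text{and}\quad Z_n(x)=a\big((R_n-|x|)^+\big)^\beta+o(R_n^\beta)
\end{equation}
uniformly in $x$. In particular, the number of zeros is equivalent to a deterministic multiple of $n^{1/(2-2\alpha)}$. We then prove that
\begin{equation}\label{E:intro2}
X_n/R_n\ \text{ converges in law to the density }\ \tfrac\beta2(1-|x|)^{\kappa}\ \text{ on }[-1,1].
\end{equation}
More precisely, on the time scale $R_n^2$, which is much shorter than $n$, the whole trajectory converges to a stationary diffusion.

The Brownian embedding used to prove \eqref{E:intro2} comes from Bertoin's work \cite{Ber} on the zeros of the elephant random walk, which builds on \cite{CGS}. There, deterministic factors turn the walk into a martingale whose increments have two possible values. This martingale is embedded in a Brownian path, and the clock of the embedding is shown to be concentrated. The number of zeros then appears as the integral of the inverse factors against a local time. Here we attach a factor to each edge, namely its current resistance. The number of crossings is again the integral of the inverse factor against a local time, but now the factor depends on the numbers being counted. This gives a closed equation, whose solution is \eqref{E:intro1}. The embedding, with its concentrated clock, then gives \eqref{E:intro2}.

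Martingales built from resistances were used by Davis \cite{Davis} and by Chen and Kozma \cite{CK} to study recurrence, and a moving natural scale is central in \cite{LST}. To identify $a$, we also use a monotone coupling of the kind developed in \cite{Tar2,BSS,HS}, which we apply to walks with different starting points.

Section 2 introduces the martingale and the embedding. Section 3 proves \eqref{E:intro1}, after some concentration estimates near the ends of the range. Section 4 bounds return times and proves the functional version of \eqref{E:intro2}.

Two questions are left open. For vertex reinforcement, I have no closed formula for $a$. Also, the exponent of $R_n$ vanishes as $\alpha\uparrow1/2$, and our estimates do not determine the growth of the range for $1/2\le\alpha<1$.

\textsl{The letters $c$ and $C$ denote positive deterministic constants that may change from line to line. They may depend on $w$ and, unless we say otherwise, on a parameter $\eps$ that has been fixed.}

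\section{A martingale and its Brownian embedding}

Throughout, $w:\{0,1,\dots\}\to(0,\infty)$ is non-decreasing, with
$$w(0)<w(1)\qquad\text{and}\qquad w(k)\sim k^\alpha\quad\text{as }k\to\infty.$$
We call $\{y,y+1\}$ the edge $y$, and write $\ell_n(y)$ for the number of times it has been crossed up to time $n$. Its weight is
$$W_n(y)=\begin{cases}w(Z_n(y))\,w(Z_n(y+1))&\text{in the vertex model,}\\ w(\ell_n(y))^2&\text{in the edge model.}\end{cases}$$
The square allows every sublinear power in the edge model, and gives the two models the same exponents. In both cases $X_0=0$ and, in the natural filtration $(\F_n)$,
$$\P(X_{n+1}=x+1\mid\F_n)=\frac{W_n(x)}{W_n(x-1)+W_n(x)}\qquad\text{on }\{X_n=x\}.$$

We take from the literature that \emph{almost surely, every site is visited infinitely often}. In the vertex model this holds for any non-decreasing $w$ which is $o(k^{\alpha'})$ for some $\alpha'<1/2$ \cite{Singh}. In the edge model it holds because $\sum_k w(k)^{-2}=\infty$ \cite{Davis}. We put $S_n=\max_{k\le n}X_k$ and write $\tau_m$ for the hitting time of $m$. Since $X$ and $-X$ have the same law, each estimate on the positive axis has a mirror image.

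Let $\ell_n^-(y)$ and $\ell_n^+(y)$ be the minimum and the maximum of $\ell_n$ over $\{y-1,y,y+1\}$. From
\begin{equation}\label{E:Zl}
2Z_n(x)=\ell_n(x-1)+\ell_n(x)+\one_{\{x=0\}}+\one_{\{X_n=x\}},
\end{equation}
we get in both models
\begin{equation}\label{E:W}
W_n(y)\ge c(1+\ell_n(y))^{2\alpha},\qquad w(\ell_n^-(y))^2\le W_n(y)\le w(1+\ell_n^+(y))^2 .
\end{equation}

The resistances $r_n(y)=1/W_n(y)$ are bounded and non-increasing in $n$. Let $e_k=X_k\wedge X_{k+1}$ be the edge crossed after time $k$, and set
$$\xi_k=(X_{k+1}-X_k)\,r_k(e_k).$$
Given $\F_k$, this variable takes two values and has mean zero. For each edge, define
$$L_n(y)=\sum_{k<n,\,e_k=y}|\xi_k|,\qquad A_n(y)=\sum_{k<n,\,e_k=y}\xi_k,\qquad Q_n(y)=\sum_{k<n,\,e_k=y}\xi_k^2,$$
and $D_n(y)=A_n(y)-\one_{\{X_n>y\}}r_n(y)$. The process $L(y)$ plays the role of a local time, and the counterpart of the counting formula in \cite{Ber} is the identity
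\begin{equation}\label{E:count}
\ell_n(y)=\sum_{k<n}W_k(y)\big(L_{k+1}(y)-L_k(y)\big).
\end{equation}

\begin{lemma}\label{L:path}
Let $\eta=\kappa\wedge\frac12$. The following hold almost surely.
\begin{enumerate}
\item[(i)] $|A_n(y)|\le C$, the limit $\Delta(y)=\lim_nA_n(y)$ exists, and $|A_n(y)-\Delta(y)|\le r_n(y)$.
\item[(ii)] $D_n(y)$ is non-decreasing in $n$. For $y\ge0$, it vanishes when $n<\tau_{y+1}$, whereas for $n\ge\tau_{y+1}$,
$$A_n(y)\ge D_n(y)\ge\delta(y):=\Big(1-\frac{w(0)}{w(1)}\Big)r_{\tau_{y+1}-1}(y).$$
\item[(iii)] $\ell_n(y)\ge cL_n(y)^\beta$, $\ W_n(y)\ge c(1+L_n(y))^\kappa$ and $Q_n(y)\le CL_n(y)^{1-\eta}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Successive crossings of an edge have opposite directions. So $A_n(y)$ is a partial sum of an alternating series whose terms decrease to $0$ in absolute value.

(ii) By inspection,
\begin{equation}\label{E:D}
D_{n+1}(y)-D_n(y)=\one_{\{X_{n+1}>y\}}\big(r_n(y)-r_{n+1}(y)\big).
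\end{equation}
The first crossing of an edge $y\ge0$ multiplies its resistance by at most $w(0)/w(1)$.

(iii) The first inequality in \eqref{E:W} gives $L_n(y)\le C\ell_n(y)^{1-2\alpha}$, and then the bound for $W_n(y)$. As $L(y)$ has bounded increments, $r_k(y)\le C(1+L_{k+1}(y))^{-\eta}$. Hence $Q_n(y)\le C\int_0^{L_n(y)}(1+u)^{-\eta}\dd u$.
\end{proof}

The next lemma contains a discrete Tanaka formula and a family of Lyapunov functions. For $y<m$, consider the martingale
$$M_n(y,m)=\sum_{k<n}\one_{\{y<X_k\le m\}}\xi_k .$$

\begin{lemma}\label{L:tanaka}
\begin{enumerate}
\item[(i)] For $y<m$,
$$L_n(y)-L_n(m)=\sum_{y<x\le m}\big(A_n(x-1)+A_n(x)\big)-2M_n(y,m).$$
\item[(ii)] Let $g\ge0$ have finite support in $\Z$, and set $\Phi_n=\sum_{y<X_n}g(y)r_n(y)$. Then
$$\E(\Phi_{n+1}-\Phi_n\mid\F_n)\le\frac{g(X_n)-g(X_n-1)}{W_n(X_n)+W_n(X_n-1)}.$$
This remains true if $g$ is random and $\F_n$-measurable.
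\end{enumerate}
\end{lemma}

\begin{proof}
The right steps from $x$ contribute $(L_n(x)+A_n(x))/2$ to $M_n(x-1,x)$, and the left steps contribute $-(L_n(x-1)-A_n(x-1))/2$. Summing over $x$ gives (i). For (ii), write $\Phi_n=\sum_yg(y)(A_n(y)-D_n(y))$. Since $D$ is non-decreasing, $\Phi_{n+1}-\Phi_n\le g(e_n)\xi_n$, and we take the conditional expectation.
\end{proof}

We shall use the embedding of \cite[Section 2]{Ber} in the following form.

\begin{lemma}\label{L:embed}
Let $(N_i)_{i\ge0}$ be a martingale in a filtration $(\mathcal G_i)$, with $N_0=0$. Suppose that $N_{i+1}-N_i\in\{u_i,-v_i\}$, where $u_i$ and $v_i$ are $\mathcal G_i$-measurable with values in $[c,C]$. On an enlarged space, there are a Brownian motion $B$, independent of $\mathcal G_0$, and times $0=T_0<T_1<\cdots$ such that $N_i=B(T_i)$, $|B-N_i|\le C$ on $[T_i,T_{i+1}]$, and
$$\E\Big(\max_{k\le K}\Big|\sum_{i<k}\frac{T_{i+1}-T_i}{u_iv_i}-k\Big|^2\Big)\le C'K\qquad\text{for all }K\ge1,$$
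where $C'$ depends only on $c$ and $C$.
\end{lemma}

\begin{proof}
To the $i$-th step attach, with fresh randomness, a Brownian path stopped on leaving $(-v_i,u_i)$ and conditioned to exit at $N_{i+1}-N_i$. The martingale property says that the two exit points have their Brownian probabilities. So, given $\mathcal G_i$ and the previous pieces, this piece is an unconditioned stopped Brownian motion. The concatenation of the pieces is thus a Brownian motion independent of $\mathcal G_0$. The duration of the $i$-th piece has conditional mean $u_iv_i$ and a bounded conditional second moment. The last claim follows from Doob's inequality.
\end{proof}

\section{Scaling limit for the numbers of visits}

Here is the precise form of \eqref{E:intro1}.

\begin{theorem}\label{T:shape}
The limit $\gamma=\lim_{y\to\infty}\E(\Delta(y))$ exists and is positive. Set
$$a=\Big(\frac{2\gamma}{\beta}\Big)^\beta,\qquad R_n=\Big(\frac{(\beta+1)n}{2a}\Big)^{1/(\beta+1)}.$$
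Then almost surely, $\max_{k\le n}X_k\sim R_n$, $\ \min_{k\le n}X_k\sim-R_n$, and
$$\lim_{n\to\infty}R_n^{-\beta}\sup_{x\in\Z}\Big|Z_n(x)-a\big((R_n-|x|)^+\big)^\beta\Big|=0 .$$
\end{theorem}

In the edge model, $\gamma=\sum_{j\ge0}(-1)^jw(j)^{-2}$, and the profile is the one found in \cite{Toth}. The proof has three parts. We show that the martingale in Tanaka's formula is negligible, we prove a law of large numbers for the $\Delta(y)$, and we solve \eqref{E:count}.

\subsection{Concentration estimates near the ends of the range}

Put $\theta=\eta/5$. For $m\ge0$ and $d\ge1$, consider the event
$$G(m,d)=\big\{|M_n(y,m)|\le d^{1-\theta}\text{ for all }m-d\le y<m\text{ and }n<\tau_{m+1}\big\},$$
which belongs to $\F_{\tau_{m+1}}$.

\begin{lemma}\label{L:G}
We have $\P\big(G(m,d)^c\mid\F_{\tau_{(m-d)^+}}\big)\le C\exp(-d^\theta)$.
\end{lemma}

\begin{proof}
We may assume that $d$ is large. Let $\lambda=d^{-1+\eta/2}$, so that $\lambda|\xi_k|\le1/2$. Fix $y\in[m-d,m)$, write $M=M(y,m)$, and let $[M]$ be the sum of its squared increments. Since $e^{u-u^2}\le1+u$ for $|u|\le1/2$, the processes $\exp(\pm\lambda M_n-\lambda^2[M]_n)$ are supermartingales. They equal $1$ at time $\tau_{(m-d)^+}$. Hence, outside an event of conditional probability at most $2d\exp(-d^{\eta/4})$,
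$$|M_n|\le\lambda[M]_n+d^{1-\eta/4}\qquad\text{for all $n$ and all such }y.$$
Let $L^*=\max_{m-d\le z\le m}L_n(z)$. By Lemma \ref{L:path}(iii), $[M]_n\le Cd\,(L^*)^{1-\eta}$. As $d^\eta(L^*)^{1-\eta}\le d+L^*$, we get
$$|M_n|\le Cd^{-\eta/4}(d+L^*).$$
If $n<\tau_{m+1}$, then $L_n(m)=0$, and Lemma \ref{L:tanaka}(i) gives $L^*\le Cd+Cd^{-\eta/4}(d+L^*)$. For large $d$ this forces $L^*\le Cd$, and then $|M_n|\le Cd^{1-\eta/4}\le d^{1-\theta}$.
\end{proof}

Let $H_m$ be the smallest $h\ge1$ such that $G(m,d)$ holds for all $d\ge h$. By Lemma \ref{L:G} and the Borel--Cantelli lemma, almost surely
\begin{equation}\label{E:H}
H_m=o(m^\eps)\qquad\text{for every }\eps>0.
\end{equation}
Lemma \ref{L:tanaka}(i) shows that for $n<\tau_{m+1}$ and $y\le m$,
\begin{equation}\label{E:LA}
\Big|L_n(y)-2\sum_{y<z<m}A_n(z)\Big|\le C(H_m+m-y)^{1-\theta}.
\end{equation}
A maximum principle turns this into a bound for the crossings. This is where the condition $2\alpha<1$ is crucial.

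\begin{lemma}\label{L:upper}
For $n<\tau_{m+1}$ and all $y\in\Z$,
$$\ell_n(y)\le C\big(H_m+(m-y)^+\big)^\beta,\qquad W_n(y)\le C\big(H_m+(m-y)^+\big)^\kappa.$$
In particular, $\delta(m)\ge cH_m^{-\kappa}$.
\end{lemma}

\begin{proof}
Write $f(y)=H_m+(m-y)^+$ and $\rho=\max_y\ell_n(y)f(y)^{-\beta}$, which is finite. Since $f(y\pm1)\le2f(y)$, \eqref{E:W} gives
$$W_n(y)\le C(1+\rho)^{2\alpha}f(y)^\kappa.$$
By \eqref{E:LA}, $L_n(y)\le Cf(y)$, and by \eqref{E:count}, $\ell_n(y)\le W_n(y)L_n(y)$. Thus $\rho\le C(1+\rho)^{2\alpha}$, so $\rho\le C$. For the last claim, take $y=m$ and $n=\tau_{m+1}-1$.
\end{proof}

Lower bounds will come from the fact that the $\delta(y)$ cannot be small on long stretches.

\begin{lemma}\label{L:delta}
Fix $\eps\in(0,1)$. Almost surely, for all large $N$, every integer interval $J\subset[0,N]$ with $|J|\ge N^\eps$ satisfies $\sum_{m\in J}\delta(m)\ge c|J|$.
\end{lemma}

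\begin{proof}
Let $K=\lfloor N^{\eps/3}\rfloor$ and $E_m=\bigcap_{h_0\le d\le K}G(m,d)$. By Lemma \ref{L:G}, we can choose the constant $h_0$ so that $\P(E_m\mid\F_{\tau_{m-K}})\ge1/2$ for all $m\ge K$. Since $E_m\in\F_{\tau_{m+1}}$, the indicators of the $E_m$ along a residue class modulo $K+1$ dominate independent fair coins.

For large $N$, each class has at least $N^{\eps/2}$ points in $J\cap[K,N]$. The probability that $E_m$ holds at fewer than a third of them is at most $\exp(-cN^{\eps/2})$. We sum over classes and intervals and apply the Borel--Cantelli lemma. For large $N$, the event $E_m$ then holds for at least a quarter of the points of each $J$.

By \eqref{E:H}, we also have $\max_{m\le N}H_m\le K$ for large $N$. In that case $E_m$ implies $H_m\le h_0$, and so $\delta(m)\ge ch_0^{-\kappa}$ by Lemma \ref{L:upper}.
\end{proof}

Set $\nu=(1-\kappa)^+$, and note that $\nu<1$.

\begin{proposition}\label{P:tip}
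Fix $\eps\in(0,1)$. Almost surely, for all large $n$ and with $m=S_n$,
\begin{equation}\label{E:tip}
\begin{aligned}
W_n(y)&\le C\big(m^\eps+(m-y)^+\big)^\kappa&&\text{for all }y,\\
W_n(y)&\ge c(m-y)^\kappa&&\text{for }0\le y\le m-2m^\eps.
\end{aligned}
\end{equation}
These bounds imply
\begin{equation}\label{E:res}
\sum_{0\le y<m}r_n(y)\le Cm^{\nu+\eps}.
\end{equation}
\end{proposition}

\begin{proof}
The upper bound follows from Lemma \ref{L:upper} and \eqref{E:H}. For $0\le y\le m-2m^\eps$, Lemmas \ref{L:path}(ii) and \ref{L:delta} give $\sum_{y<z<m}A_n(z)\ge c(m-y)$. So $L_n(y)\ge c(m-y)$ by \eqref{E:LA} and \eqref{E:H}, and Lemma \ref{L:path}(iii) yields the lower bound. The sum in \eqref{E:res} is at most $Cm^\eps+C\sum_{d=1}^md^{-\kappa}$.
\end{proof}

\subsection{A law of large numbers}

\begin{proposition}\label{P:lln}
There is $\gamma>0$ such that $\E(\Delta(y))\to\gamma$ as $y\to\infty$, and $m^{-1}\sum_{0\le y<m}\Delta(y)\to\gamma$ almost surely.
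\end{proposition}

\begin{proof}
In the edge model, $\Delta(y)$ is the same positive constant for all $y\ge0$. We turn to the vertex model.

Let $U(x,i)$, for $x\in\Z$ and $i\ge1$, be independent and uniform on $[0,1]$. For each $s\in\Z$, construct a walk $X^s$ started from $s$ as follows. At its $i$-th visit to $x$, let $Z^s_\pm(x,i)$ be the number of visits it has made to $x\pm1$. It steps to the right if and only if
$$U(x,i)\le\frac{w(Z^s_+(x,i))}{w(Z^s_+(x,i))+w(Z^s_-(x,i))}.$$
Almost surely, all these walks are recurrent. We claim that for $s<s'$ and all $(x,i)$,
\begin{equation}\label{E:mono}
Z^s_+(x,i)\le Z^{s'}_+(x,i),\qquad Z^s_-(x,i)\ge Z^{s'}_-(x,i).
\end{equation}
These inequalities imply that if $X^s$ steps to the right at $(x,i)$, then so does $X^{s'}$. We prove them by induction, in the order in which $X^s$ uses the pairs $(x,i)$.

Suppose that they hold for all the pairs used before $(x,i)$. Let $p$ and $q$ be the numbers of right and left steps of $X^s$ in its first $i-1$ departures from $x$. Define $p'$ and $q'$ likewise for $X^{s'}$. Then $p'\ge p$ and $q'\le q$. Abbreviate $z_\pm=Z^s_\pm(x,i)$ and $z'_\pm=Z^{s'}_\pm(x,i)$.

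The first $z_+$ departures of $X^s$ from $x+1$ contain exactly $p+\one_{\{s>x\}}$ left steps, and the last of them, if any, is a left step. If $z'_+<z_+$, then the first $z'_+$ of them contain fewer left steps. By the induction hypothesis, the first $z_+'$ departures of $X^{s'}$ from $x+1$ also contain fewer than $p+\one_{\{s>x\}}$ left steps. This is impossible, as they contain $p'+\one_{\{s'>x\}}$.

Similarly, the first $z'_-$ departures of $X^{s'}$ from $x-1$ contain exactly $q'+\one_{\{s'<x\}}$ right steps, and the last of them, if any, is a right step. If $z_-<z'_-$, then the first $z_-$ of them contain fewer. But by the induction hypothesis they contain at least as many as those of $X^s$, namely $q+\one_{\{s<x\}}$. This is again impossible, and \eqref{E:mono} is proved.

For $y\ge s$, summing \eqref{E:D} shows that the variable $\Delta(y)$ associated with $X^s$ is
$$\Delta^s(y)=\sum_{i\ge1}\Big(\frac1{w(i-1)}-\frac1{w(i)}\Big)\frac1{w(Z^s_-(y+1,i))}.$$
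By \eqref{E:mono}, it decreases to a limit $\Delta^{-\infty}(y)$ as $s\downarrow-\infty$. Moreover,
$$\Delta^{-\infty}(y)\le\Delta^0(y)\le\Delta^{y-K}(y)\qquad\text{for }y\ge K\ge0.$$
For fixed $K$, the two outer sequences are bounded. They are stationary and ergodic in $y$, being translation covariant functions of the field $U$. We apply the ergodic theorem to both and let $K\to\infty$. This gives the two convergences, with $\gamma=\E(\Delta^{-\infty}(0))$. Finally, $\gamma>0$ by Lemma \ref{L:delta}, since $\Delta(y)\ge\delta(y)$.
\end{proof}

\subsection{Proof of Theorem \ref{T:shape}}

Fix $\eps<1-\nu$ and an outcome for which the preceding almost sure statements and their mirror images hold. Write $m=S_n$. All error terms below are uniform in $y$.

By Lemma \ref{L:path}(i) and \eqref{E:res}, we may replace $A_n(z)$ by $\Delta(z)$ in \eqref{E:LA} for $z\ge0$, at a total cost $o(m)$. Proposition \ref{P:lln} then gives
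$$L_n(y)=2\gamma(m-y)+o(m)\qquad\text{for }-1\le y\le m.$$
Comparing this with its mirror image at $y=-1$, we see that $\min_{k\le n}X_k\sim-m$. Hence
\begin{equation}\label{E:Lprofile}
L_n(y)=2\gamma(m-|y|)^++o(m)\qquad\text{for all }y\in\Z.
\end{equation}

Say that a pair $(b_-,b_+)$ of positive numbers is admissible if
$$b_-L_n(y)^\beta-o(m^\beta)\le\ell_n(y)\le b_+L_n(y)^\beta+o(m^\beta).$$
Some pair is admissible, by Lemma \ref{L:path}(iii), Lemma \ref{L:upper}, \eqref{E:H} and \eqref{E:Lprofile}. If $(b_-,b_+)$ is admissible, then the same bounds hold for $\ell_n^\pm(y)$, because $L_n(y\pm1)=L_n(y)+o(m)$. So by \eqref{E:W},
$$b_-^{2\alpha}L_n(y)^\kappa-o(m^\kappa)\le W_n(y)\le b_+^{2\alpha}L_n(y)^\kappa+o(m^\kappa).$$
We insert these bounds, at all times $k<n$, into \eqref{E:count}. The errors add up to $o(m^\kappa)L_n(y)=o(m^\beta)$. As $L(y)$ has bounded increments,
$$\sum_{k<n}L_k(y)^\kappa\big(L_{k+1}(y)-L_k(y)\big)=L_n(y)^\beta/\beta+O(m^\kappa).$$
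Thus $(b_-^{2\alpha}/\beta,\,b_+^{2\alpha}/\beta)$ is admissible too.

The iterates of $b\mapsto b^{2\alpha}/\beta$ converge to $\beta^{-\beta}$ from any $b>0$. We conclude that
$$\ell_n(y)=a\big((m-|y|)^+\big)^\beta+o(m^\beta).$$
Summing over the $O(m)$ edges that have been crossed gives $n\sim2am^{\beta+1}/(\beta+1)$, that is, $m\sim R_n$. The theorem now follows from \eqref{E:Zl}. \qed

\medskip
By \eqref{E:W}, we have also proved that almost surely, uniformly in $y$,
\begin{equation}\label{E:Wprofile}
W_n(y)=a^{2\alpha}\big((R_n-|y|)^+\big)^\kappa+o(R_n^\kappa).
\end{equation}

\section{The trajectory at large deterministic times}

Let $Y$ be the diffusion on $(-1,1)$ with scale density $(1-|x|)^{-\kappa}$ and speed density $2(1-|x|)^\kappa$. Its generator is
$$\frac12\frac{\dd^2}{\dd x^2}-\frac{\kappa\,\mathrm{sgn}(x)}{2(1-|x|)}\frac{\dd}{\dd x}.$$
The points $\pm1$ are accessible exactly when $\alpha<1/4$. In that case we add them to the state space and make them instantaneously reflecting. Thus $1-|Y|$ is a Bessel process of dimension $\beta$ reflected at $1$. The diffusion $Y$ is recurrent and has a finite speed measure. Therefore its law at time $t$ converges in total variation to
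$$\pi(\dd x)=\tfrac\beta2(1-|x|)^\kappa\dd x$$
as $t\to\infty$; see \cite[Chapter 23]{Kal}.

\begin{theorem}\label{T:diff}
As $n\to\infty$, the process $\big(R_n^{-1}X_{n+\lfloor tR_n^2\rfloor}\big)_{t\ge0}$ converges in law, in the Skorohod topology, to the diffusion $Y$ started from $\pi$. In particular, $X_n/R_n$ converges in law to $\pi$.
\end{theorem}

Theorem \ref{T:shape} describes averages over time, and does not prevent the walk from being held near an end of its range at a prescribed time. We rule this out first. From now on $R=R_n$; note that $R^2=o(n)$.

\subsection{Uniform estimates for return times}

Let $\sigma(n)=\inf\{t\ge n:X_t=0\}$.

\begin{lemma}\label{L:return}
For every $K>0$, $\ \limsup_{n\to\infty}\P(\sigma(n)-n>KR^2)\le C/K$.
\end{lemma}

\begin{proof}
Since $(\beta+1)\nu=(2+\kappa)(1-\kappa)^+<2$, we can fix $\eps>0$ with
\begin{equation}\label{E:eps}
\nu+2\eps<1\qquad\text{and}\qquad\beta(\nu+2\eps)+\nu+\eps<2.
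\end{equation}
Put $m=S_n$ and $h=\lceil m^{\nu+2\eps}\rceil$, and condition on $\F_n$. By symmetry and the results of Section 3, we may assume that $X_n>0$, that $R/2\le m\le2R$, and that \eqref{E:tip} holds at time $n$. For large $n$, we then have $(2m)^\eps\le h\le m$.

We first show that the walk is unlikely to reach $m+h$ before $\sigma(n)$. The process
$$\Lambda_t=\sum_{y\ge0}\big(A_t(y)-D_n(y)\big),\qquad t\ge n,$$
stopped at $\sigma(n)$, is a martingale with increments $\xi_t$. All the terms of the sum are non-negative by Lemma \ref{L:path}(ii), and $\Lambda_n\le Cm^{\nu+\eps}$ by \eqref{E:res}. When the walk reaches $m+h$, the sum is at least $\sum_{m\le y<m+h}\delta(y)$. By Lemma \ref{L:delta}, this is at least $ch$ with probability tending to $1$. By the maximal inequality, the probability that $\tau_{m+h}<\sigma(n)$ is thus at most $CR^{-\eps}+o(1)$.

Now let $\varsigma$ be the first time $t\ge n$ at which either $X_t\in\{0,m+h\}$, or \eqref{E:tip} fails at time $t$. By the first step and Proposition \ref{P:tip}, $\varsigma=\sigma(n)$ with probability tending to $1$. For $n\le t<\varsigma$, we have
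$$W_t(y)\le C(m+2h-y)^\kappa\qquad\text{for }y\le m+h.$$
Apply Lemma \ref{L:tanaka}(ii) with $g(y)=(m+2h-y)^\beta\one_{\{0\le y\le m+h\}}$. For $0<x<m+h$, we have $g(x)-g(x-1)\le-\beta(m+2h-x)^\kappa$. So $\Phi$ has drift at most $-c$ on $[n,\varsigma)$, and since $\Phi\ge0$,
$$\E(\varsigma-n\mid\F_n)\le C\Phi_n\le C\sum_{0\le y<m}\big((m-y)^\beta+h^\beta\big)r_n(y).$$
By \eqref{E:tip} and \eqref{E:res}, the right-hand side is at most
$$C\big(m^2+m^{\eps(\beta+1)}+h^\beta m^{\nu+\eps}\big),$$
which is at most $Cm^2$ by \eqref{E:eps}. Markov's inequality completes the proof.
\end{proof}

In the next two statements, $\sigma=\sigma_n$ is a finite stopping time such that $X_\sigma=0$ and $\sigma_n/n\to1$ in probability, and $T>0$ is fixed.

\begin{lemma}\label{L:out}
For $0<\eps<1/4$, let $O_n$ be the number of times $t\in[\sigma,\sigma+TR^2]$ with $|X_t|>(1-\eps)R$. Then
$$\limsup_{n\to\infty}\P(O_n\ge\eps R^2)\le CT\eps^\kappa,$$
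where $C$ depends on neither $\eps$ nor $T$.
\end{lemma}

\begin{proof}
The constants in this proof do not depend on $\eps$ or $T$. By symmetry, it suffices to count the times with $X_t>(1-\eps)R$. By Theorem \ref{T:shape} and \eqref{E:Wprofile}, the following hold throughout $[\sigma,\sigma+TR^2]$ with probability tending to $1$:
\begin{itemize}
\item $X_t\le(1+\eps)R$;
\item $W_t(y)\ge cR^\kappa$ for $0\le y\le R/2+1$;
\item $W_t(y)\le C(\eps R)^\kappa$ for $y\ge(1-2\eps)R$.
\end{itemize}
Stop the walk when one of these fails, and apply Lemma \ref{L:tanaka}(ii) with
$$g(y)=\min\Big(\frac{2y^+}{R},\,1,\,\frac{((1+2\eps)R-y)^+}{4\eps R}\Big).$$
The drift of $\Phi$ is at most $CR^{-\beta}-c(\eps R)^{-\beta}\one_{\{X_t>(1-\eps)R\}}$. As $\Phi_\sigma=0$ and $\Phi\ge0$, the stopped count has expectation at most $C\eps^\beta(TR^2+1)$. We conclude with Markov's inequality.
\end{proof}

\subsection{Embedding the walk in the diffusion}

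\begin{proposition}\label{P:couple}
Let $\eps'>0$. For all large $n$, one can construct on an enlarged space a copy of $Y$, started from $0$ and independent of $\F_\sigma$, such that
$$\P\Big(\sup_{t\le T}\big|R^{-1}X_{\sigma+\lfloor tR^2\rfloor}-Y(t)\big|>\eps'\Big)\le\eps'.$$
\end{proposition}

\begin{proof}
Fix $0<\eps<1/4$, and set $b=\lfloor(1-\eps)R\rfloor$ and $I=[-b/R,b/R]$.

\emph{Step 1: erasing and unfolding.} After time $\sigma$, keep only the steps along the edges of $[-b,b]$. Let $t_0=\sigma$, let $t_i$ be the time at which the $i$-th kept step ends, and put $\tilde X_i=X_{t_i}$. Let $\psi:\R\to[-b,b]$ be the folding map, which is the identity on $[-b,b]$ and is invariant under the reflections at $\pm b$. Lift $\tilde X$ to a nearest neighbor walk $\hat X$ on $\Z$ with $\hat X_0=0$ and $\psi(\hat X_i)=\tilde X_i$, by tossing a fair coin whenever $|\tilde X_i|=b$.

For an edge $y$ of $\Z$, let $\rho_i(y)$ be $a^{2\alpha}R^\kappa$ times the resistance, at time $t_i$, of its image under $\psi$. Given the past, including $\F_{t_i}$, the walk $\hat X$ crosses an adjacent edge $y$ with probability proportional to $1/\rho_i(y)$. Define
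$$\varphi(x)=\big(1-|\psi(Rx)|/R\big)^{-\kappa},\qquad s(x)=\int_0^x\varphi(u)\,\dd u,\qquad\varphi_y=\varphi\Big(\frac{y+1/2}{R}\Big).$$
Uniformly in $n$, the function $\varphi$ is Lipschitz and takes its values in $[1,C]$.

By \eqref{E:Wprofile}, there is a deterministic sequence $\eps_n\to0$ such that, with probability tending to $1$,
\begin{equation}\label{E:rho}
(1-\eps_n)\varphi_y\le\rho_i(y)\le(1+\eps_n)\varphi_y\qquad\text{for all }y
\end{equation}
whenever $t_i\le\sigma+TR^2$. From the first index at which \eqref{E:rho} fails, we redefine $\rho_i(y)=(1-\eps_n)\varphi_y$ and continue $\hat X$ with these resistances. Then \eqref{E:rho} always holds and $\rho_i(y)$ is non-increasing in $i$. With probability tending to $1$, we still have $\psi(\hat X_i)=\tilde X_i$ whenever $t_i\le\sigma+TR^2$.

\emph{Step 2: the embedding.} The process
$$N_k=\sum_{i<k}(\hat X_{i+1}-\hat X_i)\,\rho_i(\hat X_i\wedge\hat X_{i+1})$$
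is a martingale as in Lemma \ref{L:embed}, with $u_i=\rho_i(\hat X_i)$ and $v_i=\rho_i(\hat X_i-1)$. The contribution of an edge $y$ to $N_k$ is an alternating sum whose terms are non-increasing in absolute value and satisfy \eqref{E:rho}. Up to an error $C\eps_n$, it equals $\mathrm{sgn}(\hat X_k)\varphi_y$ if $y$ lies between $0$ and $\hat X_k$, and $0$ otherwise. Therefore
$$\big|N_k-R\,s(\hat X_k/R)\big|\le C(\eps_n+1/R)\max_{i\le k}|\hat X_i|.$$
Since $|s(x)|\ge|x|$, this implies $\max_{i\le k}|\hat X_i|\le2\max_{i\le k}|N_i|$ for large $n$. By Doob's inequality, $R^{-1}\max_{i\le TR^2}|N_i|$ is tight.

We apply Lemma \ref{L:embed} and Brownian scaling. This gives a Brownian motion $B$, independent of $\F_\sigma$, and times $T_k$ with $N_k/R=B(T_k)$. Writing $o(1)$ for terms that tend to $0$ in probability uniformly in $k\le TR^2$, we have
$$\frac{\hat X_k}R=s^{-1}(B(T_k))+o(1),\qquad\sum_{i<k}\frac{T_{i+1}-T_i}{u_iv_i}=\frac k{R^2}+o(1).$$
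On $[T_i,T_{i+1}]$, the path $B$ stays within $C/R$ of $B(T_i)$, so that $u_iv_i=(1+o(1))\varphi(s^{-1}(B))^2$ there. Hence
$$J(T_k)=\frac k{R^2}+o(1),\qquad\text{where }J(t)=\int_0^t\varphi\big(s^{-1}(B(u))\big)^{-2}\dd u.$$
As $J^{-1}$ and $s^{-1}$ are Lipschitz, we obtain $\hat X_k/R=\hat Y(k/R^2)+o(1)$, with $\hat Y=s^{-1}\circ B\circ J^{-1}$.

The process $\hat Y$ is the diffusion on $\R$ with scale density $\varphi$ and speed density $2/\varphi$. Its fold $Y^I=\psi(R\hat Y)/R$ is the diffusion on $I$ with the same scale and speed, instantaneously reflected at the endpoints. This is also the law of $Y$ after the time spent outside $I$ has been erased. With additional independent randomness, we can therefore construct $Y$, independent of $\F_\sigma$, so that $Y^I$ is obtained from it in this way.

\emph{Step 3: restoring the erased time.} For $t\le T$, let $k(t)$ be the number of kept steps among the first $\lfloor tR^2\rfloor$ steps after $\sigma$. Then $0\le\lfloor tR^2\rfloor-k(t)\le2O_n$. Also, $\tilde X_{k(t)}$ is the point of $[-b,b]$ nearest to $X_{\sigma+\lfloor tR^2\rfloor}$, and by Theorem \ref{T:shape} their distance is at most $3\eps R$ with probability tending to $1$. Step 2 and Lemma \ref{L:out} now show that, outside an event of probability $CT\eps^\kappa+o(1)$,
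$$\sup_{t\le T}\big|R^{-1}X_{\sigma+\lfloor tR^2\rfloor}-Y(t)\big|\le4\eps+\sup_{t\le T}|Y^I(t)-Y(t)|+\sup_{\substack{t,t'\le T\\|t-t'|\le3\eps}}|Y(t)-Y(t')|,$$
where $C$ does not depend on $\eps$. The process $Y$ is continuous and spends no time at $\pm1$. So the right-hand side tends to $0$ in probability as $\eps\to0$, uniformly in large $n$. It remains to choose $\eps$ small enough.
\end{proof}

\subsection{Proof of Theorem \ref{T:diff}}

Fix a horizon $T'$ and a large number $K$, and take $\sigma=\sigma(n-\lfloor KR^2\rfloor)$. Since $R^2=o(n)$, we have $R_{n-\lfloor KR^2\rfloor}\sim R$. Lemma \ref{L:return} shows that $\sigma/n\to1$ in probability. It also shows that the $\F_\sigma$-measurable variable
$$\upsilon=(n-\sigma)/R^2$$
belongs to $[K/2,K]$ with probability at least $1-C/K-o(1)$.

Apply Proposition \ref{P:couple} with $T=K+T'$. Outside an event of probability $C/K+\eps'+o(1)$,
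$$\sup_{t\le T'}\big|R^{-1}X_{n+\lfloor tR^2\rfloor}-Y(\upsilon+t)\big|\le\eps'.$$
The diffusion $Y$ is independent of $\upsilon$. So, conditionally on $\upsilon\in[K/2,K]$, the total variation distance between $Y(\upsilon+\cdot)$ and the stationary diffusion is at most
$$\sup_{u\ge K/2}\big\|\P_0(Y(u)\in\cdot)-\pi\big\|_{\mathrm{TV}}.$$
Letting $n\to\infty$, then $\eps'\to0$, and finally $K\to\infty$ completes the proof. \qed

\begin{remark}
The two limit theorems fit together as follows. The profile is random-free because the walk crosses its range on the time scale $R_n^2=o(n)$, so that it averages many times before the profile changes. The rate at which the profile grows is then the equilibrium density of the fast motion. Indeed, $\dd R_n/\dd n=1/(2aR_n^\beta)$, so that
$$\frac{\dd}{\dd n}\,a(R_n-|x|)^\beta=\frac1{R_n}\cdot\frac\beta2\Big(1-\frac{|x|}{R_n}\Big)^\kappa\qquad\text{for }|x|<R_n .$$
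\end{remark}

\end{document}
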